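\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{times}
\usepackage{geometry}

\def \RR {\mathbb R}
\def \ZZ {\mathbb Z}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \QQ {\mathbb Q}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cB {\mathcal B}
\def \cE {\mathcal E}
\def \cH {\mathcal H}
\def \Tr {{\rm Tr}}
\def \Id {{\rm Id}}
\def \Ent {{\rm Ent}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Filling inequalities for convex bodies \\ in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the recently proven Kannan-Lov\'asz-Simonovits conjecture, a hypersurface that separates
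an isotropic convex body $K \subseteq \RR^n$ bounds a region of comparable volume. We extend this
isoperimetric inequality to cycles of arbitrary codimension $k$. With coefficients in $\ZZ_2$ or in $\ZZ$,
any such cycle bounds a chain whose volume is at most $C(k + \sqrt{k \log n})$ times its own.
For integer cycles of codimension two the factor is a universal constant. For real coefficients it is $Ck$,
which gives a dimension-free $L^1$ Poincar\'e inequality for differential forms of every degree.
A factor of $\sqrt{k}$ is unavoidable. The proof combines a random homotopy built from the Langevin diffusion
with an equidistribution property of almost minimal cycles.
\end{abstract}

\section{Introduction}
\label{intro}

A convex body $K \subseteq \RR^n$ is {\it isotropic} if the uniform probability measure on $K$ is centered
and has identity covariance. The isoperimetric inequality of Kannan, Lov\'asz and Simonovits (KLS) says that in this case,
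for any open set $A \subseteq K$ with a smooth boundary,
\begin{equation}
\min \{ Vol_n(A), Vol_n(K \setminus A) \} \leq C \cdot Vol_{n-1}(\partial A \cap {\rm int} K), \label{eq_KLS}
\end{equation}
where $C > 0$ is a universal constant. It was conjectured in \cite{KLS}, and it was proven in 2026 by
Song and Zhang \cite{SZ}, by Bizeul, Klartag and Lehec \cite{BKL} and by Balasubramanian and Kasiviswanathan \cite{BK}.

\medskip
Gromov's work suggests two ways of carrying (\ref{eq_KLS}) over to codimension $k \geq 2$.
The first is a {\it waist inequality} \cite{Gr_waist}, which finds one large fiber for each continuous map $K \rightarrow \RR^k$.
Such inequalities were obtained for general convex bodies by Klartag \cite{Kl}, who pointed out that a sufficiently
strong bound on waists would imply (\ref{eq_KLS}). The second is a {\it filling inequality}. We read (\ref{eq_KLS})
as saying that a hypersurface bounds something of comparable volume, and we ask the same of a cycle of codimension $k$.
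This is a statement about every single cycle, and not only about the largest member of a family.
Filling inequalities mod $2$ in codimensions $1,\ldots,k$ imply a waist inequality in codimension $k$, see
\cite{Gr_filling, Gr_sing, Guth}. In combinatorics they go by the name of coboundary expansion \cite{LM, Gr_sing}.

\medskip
In spaces with many symmetries, such as the sphere, a cycle may be filled efficiently by averaging over cones \cite{Gr_sing}.
For a general convex body and $k \geq 2$, the estimates known to us also come from cone constructions (e.g., Iwaniec and Lutoborski \cite{IL}).
They involve the diameter of $K$, which is at least $\sqrt{n}$ in the isotropic position. Our first theorem replaces the diameter
by $\sqrt{\log n}$ for each fixed codimension.

\medskip
By a cycle in $K$ we mean a rectifiable chain in the interior of $K$ that has no boundary there. As in (\ref{eq_KLS}),
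it may run into $\partial K$, and so may its filling. Volumes are counted with multiplicity. Precise definitions are given in Section \ref{sec_chains}.

\begin{theorem} \label{thm_main}
Let $K \subseteq \RR^n$ be an isotropic convex body and let $1 \leq k \leq n$. Let $Z$ be an $(n-k)$-dimensional cycle in $K$
of finite volume, with coefficients in $\ZZ_2$ or in $\ZZ$. Then there is a chain $F$ with the same coefficients such that $\partial F = Z$ and
$$ Vol_{n-k+1}(F) \leq C \left( k + \sqrt{k \log n} \right) \cdot Vol_{n-k}(Z), $$
where $C > 0$ is a universal constant.
\end{theorem}

In two cases we remove the dependence on the dimension altogether. The first is the exact analog of (\ref{eq_KLS}) for oriented cycles
of codimension two.

\begin{theorem} \label{thm_two}
Let $n \geq 2$ and let $K \subseteq \RR^n$ be an isotropic convex body. Then any $(n-2)$-dimensional integer cycle $Z$ in $K$ of finite volume
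bounds an integer chain $F$ with
$$ Vol_{n-1}(F) \leq C \cdot Vol_{n-2}(Z), $$
where $C > 0$ is a universal constant.
\end{theorem}

The second case is that of real coefficients, where a cycle of codimension $k$ is the same thing as a closed $k$-form.
We write $|\beta|$ for the Euclidean norm of a form, and we allow forms whose coefficients are measures.

\begin{theorem}[``Poincar\'e inequality for forms''] \label{thm_forms}
Let $K \subseteq \RR^n$ be an isotropic convex body and let $1 \leq k \leq n$. Let $\beta$ be a closed $k$-form in the interior of $K$ with $\int |\beta| < \infty$.
Then there is a $(k-1)$-form $\alpha$ in the interior of $K$, whose coefficients are finite measures, such that $d \alpha = \beta$ and
$$ \int |\alpha| \leq C k \int |\beta|, $$
where $C > 0$ is a universal constant.
\end{theorem}

The case $k=1$ of Theorem \ref{thm_forms} is equivalent to (\ref{eq_KLS}), which we use and do not reprove.
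The $L^2$ version of Theorem \ref{thm_forms} follows from (\ref{eq_KLS}) and a theorem of Guerini and Savo \cite{GS}, by which
the Hodge Laplacian of a convex domain has at least as large a gap on $k$-forms as on functions. For $k = 1$, one passes from $L^2$ to $L^1$
by the theorem of Buser and Ledoux \cite{Le}, see also E. Milman \cite{EM}. That argument works with level sets, which have no counterpart when $k \geq 2$.
In fact, for simplicial complexes it is false that spectral gaps imply filling inequalities mod $2$, see Gundert and Wagner \cite{GW}.
We show that under convexity, the spectral gap on functions controls fillings in all codimensions (Theorem \ref{thm_regular} below).

\medskip
The three theorems above are particular cases of a result on log-concave measures. Suppose that $\mu$ has density $e^{-V}$, with $V$ convex, and
let $\Omega$ be the interior of the support of $\mu$. The weighted mass of a chain $T$ in $\Omega$ is
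$$ M_{\mu}(T) = \int_{\Omega} e^{-V} d \| T \|, $$
where $\| T \|$ is the mass measure of $T$.

\begin{theorem} \label{thm_measure}
Let $\mu$ be a log-concave probability measure on $\RR^n$ with a density, whose covariance matrix is at most $\Id$. Let $1 \leq k \leq n$ and let $Z$
be an $(n-k)$-dimensional cycle in $\Omega$ with $M_{\mu}(Z) < \infty$. Then $Z = \partial F$ for a chain $F$ in $\Omega$ with the same coefficients, such that
$M_{\mu}(F) \leq C \Lambda \cdot M_{\mu}(Z)$. Here $C > 0$ is a universal constant, and
\begin{enumerate}
\item[(i)] $\Lambda = k + \sqrt{k \log n}$ for coefficients in $\ZZ_2$ or in $\ZZ$;
\item[(ii)] $\Lambda = k$ for coefficients in $\RR$;
\item[(iii)] $\Lambda = 1$ for coefficients in $\ZZ$ when $k = 2$.
\end{enumerate}
\end{theorem}

Some dependence on the codimension is necessary:

\begin{proposition} \label{prop_lower}
For any $1 \leq k \leq n$, and for each of the three coefficient groups, there is an isotropic convex body in $\RR^n$ and a non-zero cycle $Z$ of codimension $k$ in it,
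such that the volume of any filling of $Z$ is at least $\sqrt{k+2} \cdot Vol_{n-k}(Z)$.
\end{proposition}

We conjecture that $\Lambda = \sqrt{k}$ is the correct answer for all three groups. Our results fall short of this in two respects.
We do not know whether the logarithm in (i) is needed, and our dependence on $k$ is linear.

\medskip
Let us describe the proof. If the filling inequality fails, then there is a non-zero cycle whose mass cannot be reduced by adding
the boundary of a small chain. This cycle has a small mean curvature. The use of such an extremal cycle goes back to Almgren \cite{Alm},
and it is the subject of Section \ref{sec_chains}. We then push the cycle by a stochastic flow, an idea used by Elworthy and Rosenberg \cite{ER} for proving
vanishing theorems in homology. The trace that such a flow leaves over time has infinite mass. In Section \ref{sec_homotopy}
we fix the time and vary the speed of the flow instead. The velocity of the resulting homotopy turns out to be a martingale,
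by a computation related to the forward-backward decomposition of Lyons and Zheng \cite{LZ}, and this bounds its mass independently of $n$.

\medskip
In Section \ref{sec_gap} we show that a spectral gap makes the flow contract at most points. This is of no use for an arbitrary cycle,
which may sit in the exceptional region. Section \ref{sec_spread} shows that the extremal cycle cannot do so: after a time of order $k$, the diffusion spreads
its mass almost uniformly. Here we compare the Langevin diffusion with a diffusion whose noise is missing in $k$ directions. Diffusions of this kind
were used by Soner and Touzi \cite{ST} for representing the mean curvature flow. The theorems are proven in Section \ref{sec_proofs}.

\medskip
We write $\| A \|$ and $\| A \|_{HS}$ for the operator norm and the Hilbert-Schmidt norm of a matrix $A$. The Poincar\'e constant $C_P(\mu)$ is the least number
such that $Var_{\mu}(f) \leq C_P(\mu) \int |\nabla f|^2 d\mu$ for all locally Lipschitz $f \in L^2(\mu)$. The form of the KLS inequality
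that we use is \cite[Theorem 1.1]{BKL}: for any log-concave probability measure $\mu$ on $\RR^n$,
\begin{equation}
C_P(\mu) \leq C_0 \| Cov(\mu) \|, \label{eq_KLS2}
\end{equation}
where $C_0$ is a universal constant. A probability measure on $\RR^n$ is called {\it regular} if its density is $e^{-V}$, where $V$ is smooth and convex,
and each of its derivatives of order at least one is bounded.

\section{Chains and almost minimal cycles}
\label{sec_chains}

Let $\Omega \subseteq \RR^n$ be open. A $d$-dimensional {\it chain} in $\Omega$ with coefficients in $\ZZ$ or $\ZZ_2$ is a rectifiable flat chain
of locally finite mass. A chain with real coefficients is a $d$-current of locally finite mass, that is, a Radon measure with values in $\wedge^d \RR^n$.
Supports need not be compact, and boundaries are computed in $\Omega$. A chain $T$ is {\it normal} if $\partial T$ is a chain as well, and it is a {\it cycle} if $\partial T = 0$.

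\medskip
We equip $\wedge^d \RR^n$ with its Euclidean norm. In all three cases a chain $T$ has a mass measure $\| T \|$ and a Borel field $\xi$ of unit $d$-vectors,
defined up to a sign in the case of $\ZZ_2$. For a real chain, $\| T \|$ is the total variation with respect to the Euclidean norm.
It agrees with the usual mass measure when $T$ is rectifiable or has codimension one. A $k$-form $\beta$ defines the real $(n-k)$-chain $\vphi \mapsto \int \beta \wedge \vphi$.
The mass measure of this chain is $|\beta|$, and its boundary corresponds to $\pm d \beta$.

\medskip
A matrix acts on multivectors through its exterior powers. We need three standard facts, see Federer \cite[Sections 4.1, 4.2]{Fed}, Fleming \cite{Fl} and White \cite[Appendix]{Wh}.
\begin{enumerate}
\item[(A)] Suppose that $F_1, F_2, \ldots$ are normal chains, and that $\| F_j \| + \| \partial F_j \|$ is bounded on each compact set, uniformly in $j$.
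Then a subsequence converges, together with its boundaries, to a normal chain. The convergence is weak in the real case and locally flat in the other cases.
Masses with a continuous, non-negative weight are lower semi-continuous under this convergence.
\item[(B)] If $\phi$ is a diffeomorphism between open sets, then $\partial \phi_{\#} T = \phi_{\#} \partial T$, and for any Borel function $g \geq 0$,
$$ \int g \, d \| \phi_{\#} T \| = \int g(\phi) \, |D \phi \, \xi| \, d \| T \|. $$
\item[(C)] Let $\Psi: [0,1] \times \RR^n \rightarrow \RR^n$ be smooth and proper, with $\Psi_0$ the identity, and let $Z$ be a cycle in $\RR^n$.
Then $F = \Psi_{\#}([0,1] \times Z)$ is a normal chain with $Z + \partial F = (\Psi_1)_{\#} Z$, and
$$ \int g \, d \| F \| \leq \int_0^1 \int g(\Psi_{\sigma}) \, | \partial_{\sigma} \Psi_{\sigma} \wedge D \Psi_{\sigma} \, \xi | \, d \| Z \| \, d \sigma. $$
\end{enumerate}

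For a unit $(n-k)$-vector $\xi$, define a symmetric matrix $N$ by $\langle N w, w \rangle = |w \wedge \xi|^2$.
When $\xi$ is simple, $N$ is the orthogonal projection onto the normal space. We write $*$ for the Hodge star.

\begin{lemma} \label{lem_algebra}
We have $0 \leq N \leq \Id$ and $\Tr N = k$. For any matrix $A$,
\begin{equation}
\left. \frac{d}{d \eps} \right|_{\eps = 0} |(\Id + \eps A) \xi| = \Tr \left( (\Id - N) A \right). \label{eq_var}
\end{equation}
If $\det D > 0$ and $J = (D^{-1})^T$, then
\begin{equation}
*(D \xi) = \det D \cdot J (* \xi). \label{eq_cof}
\end{equation}
If in addition $\| J \| \leq 1$, then for any $u \in \RR^n$, setting $w = J^T u$,
\begin{equation}
|u \wedge D \xi| \leq \det D \cdot \sqrt{ \langle N w, w \rangle }. \label{eq_sweep}
\end{equation}
\end{lemma}

\begin{proof}
Write $\iota_w$ for the contraction with $w$. Since $|w \wedge \xi|^2 + |\iota_w \xi|^2 = |w|^2$, the quadratic form of $\Id - N$ is $|\iota_w \xi|^2$, and $0 \leq N \leq \Id$.
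Each basic $(n-k)$-vector omits $k$ indices, hence $\sum_i |e_i \wedge \xi|^2 = k$.
The derivative in (\ref{eq_var}) equals
$$ \sum_{i,j} A_{ij} \langle e_i \wedge \iota_{e_j} \xi, \xi \rangle = \sum_{i,j} A_{ij} \langle \iota_{e_j} \xi, \iota_{e_i} \xi \rangle, $$
which proves (\ref{eq_var}). Formula (\ref{eq_cof}) is Jacobi's identity for complementary minors, and it holds for multivectors of any degree.
Applying it to $w \wedge \xi$, for which $D(w \wedge \xi) = u \wedge D \xi$, we obtain (\ref{eq_sweep}).
\end{proof}

From now until the end of Section \ref{sec_spread} we fix a regular measure $\mu$ with density $e^{-V}$. We abbreviate $M = M_{\mu}$, and all chains are chains in $\RR^n$
with coefficients in one of the three groups. With a cycle $Z$ such that $0 < M(Z) < \infty$ we associate the probability measure
\begin{equation}
m = \frac{e^{-V} \| Z \|}{M(Z)} \label{eq_m}
\end{equation}
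and the Borel matrix field $N$ determined by $\xi$.

\begin{definition}[``almost minimal cycle'']
Let $\eta > 0$. A cycle $Z$ with $M(Z) < \infty$ is $\eta$-minimal if for any normal chain $F$ of one dimension more,
\begin{equation}
M(Z) \leq M(Z + \partial F) + \eta M(F). \label{eq_min}
\end{equation}
\end{definition}

\begin{lemma} \label{lem_extremal}
Assume that zero is the only $\eta$-minimal cycle of codimension $k$. Then any cycle $Z$ of codimension $k$ with $M(Z) < \infty$
bounds a chain $F$ with $M(F) \leq M(Z) / \eta$.
\end{lemma}

\begin{proof}
By (A), the functional $M(Z - \partial F) + \eta M(F)$ attains its minimum over all normal chains at some $F_0$. The minimum is at most $M(Z)$, as we may take $F = 0$.
Comparing $F_0$ with $F_0 - F$ and using $M(F_0 - F) \leq M(F_0) + M(F)$, we see that $Z - \partial F_0$ is $\eta$-minimal. Hence $Z = \partial F_0$ and $\eta M(F_0) \leq M(Z)$.
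\end{proof}

The next lemma says that the weighted mean curvature of an $\eta$-minimal cycle is at most $\eta$.

\begin{lemma} \label{lem_stationary}
Let $Z \neq 0$ be $\eta$-minimal. Then there is a Borel vector field $h$ with $|h| \leq \eta$ such that for any smooth, bounded vector field $b$ with a bounded derivative,
\begin{equation}
\int \left[ \Tr \left( (\Id - N) Db \right) + \langle h - \nabla V, b \rangle \right] dm = 0. \label{eq_stat}
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $b$ is compactly supported, and set
$$ \delta(b) = \int \left[ \Tr ( (\Id - N) Db ) - \langle \nabla V, b \rangle \right] dm. $$
Apply (C) with $\Psi_{\sigma}(x) = x + \sigma \eps b(x)$, where $|\eps|$ is small.
By (B), (C) and (\ref{eq_var}),
$$ \frac{M(Z + \partial F)}{M(Z)} = 1 + \eps \delta(b) + O(\eps^2), \qquad \frac{M(F)}{M(Z)} \leq |\eps| \int |b| \, dm + O(\eps^2). $$
Since $\eps$ may have either sign, (\ref{eq_min}) implies that $|\delta(b)| \leq \eta \int |b| dm$. The duality between $L^1(m)$ and $L^{\infty}(m)$ now provides $h$.
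For a general $b$ we multiply by cutoff functions and use dominated convergence, recalling that $\nabla V$ is bounded.
\end{proof}

\section{A random homotopy}
\label{sec_homotopy}

Let $B_t$ be a standard Brownian motion in $\RR^n$. The Langevin diffusion and its derivative flow are defined by
\begin{equation}
d X_t = -\nabla V(X_t) dt + \sqrt{2} \, d B_t, \qquad \frac{d J_t}{dt} = -\nabla^2 V(X_t) J_t, \qquad J_0 = \Id. \label{eq_langevin}
\end{equation}
Since $V$ is convex, $|J_t v|$ is non-increasing in $t$ for any $v \in \RR^n$, and so $\| J_t \| \leq 1$.
We write $\EE_y$ for the expectation when $X_0 = y$, and $P_t g(y) = \EE_y g(X_t)$. The generator of $P_t$ is $L = \Delta - \langle \nabla V, \nabla \rangle$, and $\mu$ is invariant.

\medskip
Let $\cB$ be the class of smooth, tensor-valued functions on $\RR^n$ that are bounded together with each of their derivatives. For $\alpha \in \cB$ with values in $(\RR^n)^{\otimes p}$, set
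$$ Q_t \alpha(y) = \EE_y \left[ (J_t^T)^{\otimes p} \, \alpha(X_t) \right]. $$
By the Markov property $Q_{s+t} = Q_s Q_t$, and $|Q_t \alpha| \leq P_t |\alpha|$. We regard $\wedge^k \RR^n$ as a subspace of $(\RR^n)^{\otimes k}$, so that $Q_t$ acts also on fields of $k$-vectors.
The two Euclidean norms on this subspace differ by a constant factor, which plays no role below.

\begin{proposition} \label{prop_homotopy}
Let $Z$ be a cycle of codimension $k$ with $0 < M(Z) < \infty$, let $m$ be as in (\ref{eq_m}), and let $\tau > 0$. Then there is a random normal chain $F$ such that
\begin{align}
\EE M(F) & \leq \sqrt{2 k \tau} \cdot M(Z), \label{eq_cost} \\
\EE M(Z + \partial F) & \leq M(Z) \int \EE_y \| J_{\tau} \| \, dm(y). \label{eq_quenched}
\end{align}
In the case of real coefficients, the averaged chain $\bar{F} = \EE F$ is normal, it satisfies $M(\bar{F}) \leq \sqrt{2 k \tau} \cdot M(Z)$, and
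\begin{equation}
M(Z + \partial \bar{F}) \leq M(Z) \cdot \sup_{\alpha} \int |Q_{\tau} \alpha| \, dm, \label{eq_annealed}
\end{equation}
where the supremum runs over all fields of $k$-vectors $\alpha \in \cB$ with $|\alpha| \leq 1$.
\end{proposition}

\begin{proof}
For $\sigma \in [0,1]$ and $y \in \RR^n$, let $Y_t$ solve
\begin{equation}
Y_t = y + \sigma^2 \int_0^t \nabla V(Y_s) ds + \sqrt{2} \sigma B_t \qquad \qquad (0 \leq t \leq \tau). \label{eq_flow}
\end{equation}
Note that the sign of the drift is opposite to the one in (\ref{eq_langevin}). For each Brownian path, (\ref{eq_flow}) is an ordinary differential equation
for $Y_t - \sqrt{2} \sigma B_t$. Therefore $\Psi_{\sigma}(y) := Y_{\tau}$ is smooth in $(\sigma, y)$, each $\Psi_{\sigma}$ is a diffeomorphism of $\RR^n$, and $\Psi_0$ is the identity.
The map $\Psi$ is proper because $|\Psi_{\sigma}(y) - y|$ is bounded. Let $F$ be the chain provided by (C).

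\medskip
Fix $\sigma$ and $y$. Write $D_t = \partial Y_t / \partial y$, $R_t = (D_t^{-1})^T$ and $H_t = \nabla^2 V(Y_t)$. Then
$$ \frac{d D_t}{dt} = \sigma^2 H_t D_t, \qquad \frac{d R_t}{dt} = -\sigma^2 H_t R_t, \qquad \det D_{\tau} = \exp \left( \sigma^2 \int_0^{\tau} \Delta V(Y_t) dt \right), $$
and in particular $\| R_t \| \leq 1$. By It\^o's formula,
$$ V(Y_{\tau}) - V(y) = \sqrt{2} \sigma \int_0^{\tau} \langle \nabla V(Y_t), d B_t \rangle + \sigma^2 \int_0^{\tau} \left( |\nabla V|^2 + \Delta V \right)(Y_t) dt. $$
The terms involving $\Delta V$ cancel, and we obtain
\begin{equation}
e^{-V(Y_{\tau})} \det D_{\tau} = e^{-V(y)} \cdot \cE, \label{eq_girsanov}
\end{equation}
where
$$ \cE = \exp \left( -\sqrt{2} \sigma \int_0^{\tau} \langle \nabla V(Y_t), d B_t \rangle - \sigma^2 \int_0^{\tau} |\nabla V(Y_t)|^2 dt \right). $$
Since $\nabla V$ is bounded, Girsanov's theorem applies. The measure $\QQ = \cE \cdot \PP$, which depends on $\sigma$ and $y$, is a probability measure, and under it
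$$ \hat{B}_t = B_t + \sqrt{2} \sigma \int_0^t \nabla V(Y_s) ds $$
is a Brownian motion. Moreover, $d Y_t = -\sigma^2 \nabla V(Y_t) dt + \sqrt{2} \sigma d \hat{B}_t$. Thus when $\sigma = 1$, the pair $(Y, R)$ has under $\QQ$ the law of the pair $(X, J)$ started at $y$.

\medskip
We compute the mass of $Z' = Z + \partial F = (\Psi_1)_{\#} Z$. By (B), (\ref{eq_cof}) and (\ref{eq_girsanov}),
$$ \EE M(Z') = \int \EE \left[ \cE \cdot |R_{\tau} (* \xi)| \right] e^{-V} d \| Z \| = M(Z) \int \EE_y |J_{\tau} (* \xi(y))| \, dm(y). $$
Here $* \xi$ is a unit $k$-vector, so $|J_{\tau} (* \xi)| \leq \| J_{\tau} \|^k \leq \| J_{\tau} \|$. This proves (\ref{eq_quenched}).

\medskip
Next we bound the mass of $F$. Set $U_t = \partial Y_t / \partial \sigma$. Differentiating (\ref{eq_flow}) gives
$$ U_t = \sigma^2 \int_0^t H_s U_s ds + 2 \sigma \int_0^t \nabla V(Y_s) ds + \sqrt{2} B_t = \sigma^2 \int_0^t H_s U_s ds + \sqrt{2} \hat{B}_t. $$
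The last equality is the key point: the gradient of $V$, on which we have no useful bound, is absorbed into the new Brownian motion.
It follows that $d (R_t^T U_t) = \sqrt{2} R_t^T d \hat{B}_t$, and hence
$$ W := R_{\tau}^T U_{\tau} = \sqrt{2} \int_0^{\tau} R_t^T d \hat{B}_t. $$
The matrix $N = N(y)$ is not random. By the It\^o isometry,
\begin{equation}
\EE_{\QQ} \langle N W, W \rangle = 2 \, \EE_{\QQ} \int_0^{\tau} \Tr (N R_t^T R_t) dt \leq 2 \tau \, \Tr N = 2 k \tau. \label{eq_iso}
\end{equation}
From (C), (\ref{eq_sweep}), (\ref{eq_girsanov}) and (\ref{eq_iso}),
$$ \EE M(F) \leq \int_0^1 \int \EE_{\QQ} \sqrt{\langle N W, W \rangle} \; e^{-V} d \| Z \| \, d \sigma \leq \sqrt{2 k \tau} \cdot M(Z), $$
which is (\ref{eq_cost}).

\medskip
Finally, suppose that the coefficients are real. In view of (\ref{eq_cost}) and (\ref{eq_quenched}), the currents $\bar{F} = \EE F$ and $Z + \partial \bar{F} = \EE Z'$ are well-defined.
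Their weighted masses are at most $\EE M(F)$ and $\EE M(Z')$, respectively. Let $\alpha$ be a smooth, compactly supported field of $k$-vectors with $|\alpha| \leq 1$.
By (\ref{eq_cof}) and (\ref{eq_girsanov}), the integral of $e^{-V} \alpha$ against the vector-valued measure $*(\EE Z')$ equals
$$ \int \EE \left[ \cE \cdot \langle R_{\tau} (* \xi), \alpha(Y_{\tau}) \rangle \right] e^{-V} d \| Z \| = M(Z) \int \langle * \xi, Q_{\tau} \alpha \rangle \, dm. $$
The supremum of the left-hand side over all such $\alpha$ is $M(\EE Z')$, and (\ref{eq_annealed}) follows.
\end{proof}

\section{Contraction from a spectral gap}
\label{sec_gap}

In this section and in the next one we assume that $C_P(\mu) \leq 1$. We show that the integrands in (\ref{eq_quenched}) and (\ref{eq_annealed}) are small on average
with respect to $\mu$. The first lemma is a weighted variant of the comparison in \cite{GS}.

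\begin{lemma} \label{lem_vector}
For any vector field $u \in \cB$,
$$ \int |u|^2 d \mu \leq 2 \int \left( \| Du \|_{HS}^2 + \langle \nabla^2 V u, u \rangle \right) d \mu. $$
\end{lemma}

\begin{proof}
Write $I$ for the integral on the right-hand side and $\bar{u} = \int u \, d \mu$. The Poincar\'e inequality gives $\int |u - \bar{u}|^2 d \mu \leq I$, so it suffices to prove that $|\bar{u}|^2 \leq I$.
Set $g = {\rm div} \, u - \langle \nabla V, u \rangle$. Then $\int g f d \mu = -\int \langle u, \nabla f \rangle d \mu$ when $f$ is linear or belongs to $\cB$. Integrating by parts twice,
$$ \int g^2 d \mu = -\int \langle u, \nabla g \rangle d \mu = \int \Big( \sum_{i,j} \partial_i u_j \, \partial_j u_i + \langle \nabla^2 V u, u \rangle \Big) d \mu \leq I. $$
For a unit vector $\theta$, the function $\langle x, \theta \rangle$ has variance at most one. Since $\int g \, d\mu = 0$,
$$ \langle \bar{u}, \theta \rangle = -\int g(x) \langle x, \theta \rangle d \mu(x) \leq \sqrt{I}. \qedhere $$
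\end{proof}

\begin{proposition} \label{prop_contraction}
Let $p \geq 1$ and let $\alpha \in \cB$ take values in $(\RR^n)^{\otimes p}$. Then for any $t \geq 0$,
\begin{equation}
\| Q_t \alpha \|_{L^2(\mu)} \leq e^{-t/2} \| \alpha \|_{L^2(\mu)}. \label{eq_L2}
\end{equation}
Furthermore,
\begin{equation}
\int \EE_y \| J_t \| \, d \mu(y) \leq \sqrt{n} \cdot e^{-t/4}. \label{eq_HS}
\end{equation}
\end{proposition}

\begin{proof}
Set $\alpha_t = Q_t \alpha$. Since $\mu$ is regular, we may differentiate (\ref{eq_langevin}) with respect to the starting point any number of times. Hence $\alpha_t \in \cB$, with bounds that are locally uniform in $t$.
By the Feynman-Kac formula,
$$ \partial_t \alpha_t = L \alpha_t - \sum_{i=1}^p H^{(i)} \alpha_t, $$
where $H^{(i)}$ is the matrix $\nabla^2 V$ acting on the $i^{th}$ index. All of the operators $H^{(i)}$ are positive semi-definite. Keeping only the first one,
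$$ \frac{d}{dt} \int |\alpha_t|^2 d \mu \leq -2 \int \left( |\nabla \alpha_t|^2 + \langle H^{(1)} \alpha_t, \alpha_t \rangle \right) d \mu \leq -\int |\alpha_t|^2 d \mu. $$
In the last step we applied Lemma \ref{lem_vector} to each of the vector fields obtained by fixing all indices of $\alpha_t$ but the first. This proves (\ref{eq_L2}).

\medskip
Now take $p = 2$ and $\alpha \equiv \Id$. Then $Q_t \alpha(y) = \EE_y J_t^T J_t$, and by (\ref{eq_L2}),
$$ \int \EE_y \| J_t \|_{HS}^2 \, d \mu(y) = \int \langle Q_t \alpha, \Id \rangle d \mu \leq n e^{-t/2}. $$
Inequality (\ref{eq_HS}) follows by Cauchy-Schwarz.
\end{proof}

The factor $\sqrt{n}$ in (\ref{eq_HS}) is the only source of the logarithm in Theorem \ref{thm_main}.

\section{Almost minimal cycles are well spread}
\label{sec_spread}

For a probability measure $\nu$ write $\nu_t$ for the law of $X_t$ when $X_0$ has law $\nu$. We denote by $W_2$ the quadratic transportation distance, and we set
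$d_{TV}(\nu, \nu') = \sup_A |\nu(A) - \nu'(A)|$. When $d \nu = q \, d \mu$, the relative entropy and the Fisher information are
$$ \Ent(\nu) = \int q \log q \, d \mu, \qquad I(\nu) = 4 \int |\nabla \sqrt{q}|^2 d \mu. $$

\begin{theorem} \label{thm_spread}
Let $\mu$ be regular with $C_P(\mu) \leq 1$, and let $0 < \eta \leq 1/2$. Let $m$ be a probability measure on $\RR^n$, and let $N$ and $h$ be Borel fields
with $0 \leq N \leq \Id$, $\Tr N = k$ and $|h| \leq \eta$, such that (\ref{eq_stat}) holds. Then for any $t > 0$,
$$ d_{TV}(m_t, \mu)^2 \leq \frac{2k}{t} + 2 \eta^2. $$
\end{theorem}

We emphasize that neither the dimension nor the location of $m$ enters this estimate. The proof relies on two known results.

\medskip
The first is the superposition principle, see Figalli \cite[Theorem 2.6]{Fi} or Trevisan \cite[Theorem 2.5]{Tr}. Let $a$ be a bounded Borel field of positive semi-definite matrices and let $v$ be a bounded Borel vector field.
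Suppose that a probability measure $m$ satisfies
$$ \int \left[ \Tr (a \nabla^2 \vphi) + \langle v, \nabla \vphi \rangle \right] dm = 0 $$
for all smooth, compactly supported functions $\vphi$. Then the corresponding martingale problem has a solution whose law is $m$ at all times.
Equivalently \cite[Section 5.4]{KS}, the equation $d Y_t = v(Y_t) dt + \sqrt{2 a(Y_t)} \, d B_t$ has a weak solution with this property.

\medskip
The second is that $\nu_t$ is the gradient flow of $\Ent$, which is displacement convex because $V$ is convex. See Ambrosio, Gigli and Savar\'e \cite[Theorems 11.2.1 and 11.2.8]{AGS}.
Consequently, if $\nu$ and $\nu'$ have finite second moments and $0 < s < t$, then
\begin{equation}
\Ent(\nu_s) \leq \Ent(\nu') + \frac{W_2^2(\nu, \nu')}{2s}, \qquad \Ent(\nu_s) - \Ent(\nu_t) = \int_s^t I(\nu_u) du. \label{eq_EVI}
\end{equation}
Taking $\nu' = \mu$ we see that these entropies are finite.

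\begin{lemma} \label{lem_moment}
Under the assumptions of Theorem \ref{thm_spread}, $\int |x|^2 dm(x) < \infty$.
\end{lemma}

\begin{proof}
The Poincar\'e inequality implies that $\int e^{|x|} d \mu < \infty$, see \cite[Proposition 4.4.2]{BGL}. The function $|x| - V(x)$ is Lipschitz and its exponential is integrable, hence it is bounded from above.
By convexity,
$$ \langle \nabla V(x), x \rangle \geq V(x) - V(0) \geq |x| - a $$
for some number $a > 0$. For $r > 0$ set $\theta_r(x) = \sqrt{1 + |x|^2} / (1 + |x|^2 / r^2)$, and note that $|x| |\nabla \theta_r| \leq 3 \theta_r$.
The field $b(x) = \theta_r(x) x$ may be used in (\ref{eq_stat}), and it satisfies $\Tr((\Id - N) Db) \leq (n+3) \theta_r$. Since $\eta \leq 1/2$, we obtain
$$ \int \theta_r(x) \left( \frac{|x|}{2} - a - n - 3 \right) dm(x) \leq 0. $$
The negative part of the integrand is bounded uniformly in $r$. Letting $r \rightarrow \infty$, the lemma follows by monotone convergence.
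\end{proof}

\begin{lemma} \label{lem_coupling}
Under the assumptions of Theorem \ref{thm_spread}, for any $t > 0$,
$$ W_2^2(m, m_t) \leq 4 k t + 4 \eta^2 t^2. $$
\end{lemma}

\begin{proof}
Substitute $b = \nabla \vphi$ in (\ref{eq_stat}). By the superposition principle, on some filtered probability space there are a Brownian motion $B$ and a process $Y$ such that $Y_s$ has law $m$ for all $s$, and
$$ d Y_s = (h - \nabla V)(Y_s) ds + \sqrt{2} \, (\Id - N(Y_s))^{1/2} d B_s. $$
Let $X$ solve (\ref{eq_langevin}) with the same Brownian motion and with $X_0 = Y_0$. Then $X_t$ has law $m_t$. The eigenvalues $\lambda_i$ of $N$ lie in $[0,1]$, hence
$$ \| \Id - (\Id - N)^{1/2} \|_{HS}^2 = \sum_i \left(1 - \sqrt{1 - \lambda_i} \right)^2 \leq \sum_i \lambda_i = k. $$
Moreover, $\langle X_s - Y_s, \nabla V(X_s) - \nabla V(Y_s) \rangle \geq 0$. By It\^o's formula,
$$ \EE |X_s - Y_s|^2 \leq 2 k s + 2 \eta \int_0^s \EE |X_u - Y_u| du. $$
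The number $S = \sup_{s \leq t} \EE |X_s - Y_s|^2$ is finite, since all coefficients are bounded. It satisfies
$S \leq 2kt + 2 \eta t \sqrt{S} \leq 2kt + S/2 + 2 \eta^2 t^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spread}]
By Lemma \ref{lem_moment} we may use (\ref{eq_EVI}) with $\nu = m$, $\nu' = m_t$ and $s = t/2$. Together with Lemma \ref{lem_coupling}, this gives
$$ \int_{t/2}^t I(m_u) du = \Ent(m_{t/2}) - \Ent(m_t) \leq \frac{W_2^2(m, m_t)}{t} \leq 4k + 4 \eta^2 t. $$
Hence there exists $u \in [t/2, t]$ with $I(m_u) \leq 8k/t + 8 \eta^2$. Let $q = d m_u / d \mu$. By the Cauchy-Schwarz inequality and the Poincar\'e inequality,
$$ d_{TV}(m_u, \mu)^2 = \frac{1}{4} \left( \int |\sqrt{q} - 1| (\sqrt{q} + 1) d \mu \right)^2 \leq 1 - \left( \int \sqrt{q} \, d \mu \right)^2 = Var_{\mu}(\sqrt{q}) \leq \frac{I(m_u)}{4}. $$
Since $\mu$ is invariant, $d_{TV}(m_t, \mu) \leq d_{TV}(m_u, \mu)$, and the proof is complete.
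\end{proof}

\section{The filling inequalities}
\label{sec_proofs}

The following theorem bounds the filling constants of a regular measure in terms of its spectral gap. It does not depend on the KLS inequality.

\begin{theorem} \label{thm_regular}
Let $\mu$ be a regular measure on $\RR^n$ and let $1 \leq k \leq n$. Then any cycle $Z$ of codimension $k$ in $\RR^n$ with $M_{\mu}(Z) < \infty$ bounds a chain $F$ with
$$ M_{\mu}(F) \leq \Lambda' \sqrt{C_P(\mu)} \cdot M_{\mu}(Z). $$
Here $\Lambda' = 24 k + 4 \sqrt{k \log n}$ for coefficients in $\ZZ_2$ or $\ZZ$, and $\Lambda' = 24 k$ for real coefficients.
\end{theorem}

\begin{proof}
Under a dilation, both $M_{\mu}(F) / M_{\mu}(Z)$ and $\sqrt{C_P(\mu)}$ scale like a length. We may thus assume that $C_P(\mu) = 1$. Set $\eta = 1 / \Lambda' < 1/8$.
By Lemma \ref{lem_extremal}, it suffices to show that there is no non-zero $\eta$-minimal cycle of codimension $k$. Suppose that $Z$ is such a cycle, and let $m$ be as in (\ref{eq_m}).
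Set $t = 64 k$. Lemma \ref{lem_algebra}, Lemma \ref{lem_stationary} and Theorem \ref{thm_spread} imply that $d_{TV}(m_t, \mu) \leq 1/4$. Therefore, for any Borel function $g: \RR^n \rightarrow [0,1]$,
\begin{equation}
\int P_t g \, dm \leq \frac{1}{4} + \int g \, d \mu. \label{eq_transfer}
\end{equation}

Consider first coefficients in $\ZZ_2$ or $\ZZ$. Put $s = 2 \log n + 6$, $\tau = t + s$ and $g(y) = \EE_y \| J_s \|$.
The matrix $J_{\tau}$ is the product of the derivative flow over $[t, \tau]$ and of the contraction $J_t$. By the Markov property, $\EE_y \| J_{\tau} \| \leq P_t g(y)$. From (\ref{eq_transfer}) and (\ref{eq_HS}),
$$ \int \EE_y \| J_{\tau} \| \, dm(y) \leq \frac{1}{4} + \sqrt{n} e^{-s/4} < \frac{1}{2}. $$
Apply (\ref{eq_min}) to the random chain $F$ from Proposition \ref{prop_homotopy}, take expectations and divide by $M_{\mu}(Z)$. By (\ref{eq_cost}) and (\ref{eq_quenched}),
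\begin{equation}
1 \leq \frac{1}{2} + \eta \sqrt{2 k \tau}. \label{eq_final}
\end{equation}
However, $2 \sqrt{2 k \tau} \leq \sqrt{560 k^2 + 16 k \log n} < \Lambda'$, in contradiction to (\ref{eq_final}).

\medskip
For real coefficients put $s = 6$ and $\tau = t + s$. Let $\alpha \in \cB$ be a field of $k$-vectors with $|\alpha| \leq 1$, and let $g = |Q_s \alpha|$. Then $|Q_{\tau} \alpha| \leq P_t g$. From (\ref{eq_transfer}) and (\ref{eq_L2}),
$$ \int |Q_{\tau} \alpha| \, dm \leq \frac{1}{4} + e^{-s/2} < \frac{1}{2}. $$
Applying (\ref{eq_min}) to the averaged chain $\bar{F}$ and using (\ref{eq_annealed}), we arrive at (\ref{eq_final}) again. This time $2 \sqrt{2 k \tau} \leq \sqrt{560} \, k < \Lambda'$, which is again a contradiction.
\end{proof}

We pass to general log-concave measures by approximation.

\begin{proof}[Proof of Theorem \ref{thm_measure}, parts (i) and (ii)]
We may assume that $0 \in \Omega$. Let $A \subseteq \Omega$ be a convex body with a smooth boundary that contains the origin in its interior, and let $\mu_A$ be the conditioning of $\mu$ to $A$.
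We first fill $Z$ inside $A$.

\medskip
Choose $\lambda > 1$ with $\lambda A \subseteq \Omega$. Let $\chi: [0, \lambda) \rightarrow [1, \infty)$ be a smooth, non-decreasing function that equals one on $[0,1]$ and equals $1 / (\lambda - r)$ for $r$ close to $\lambda$.
Writing $\| \cdot \|_A$ for the Minkowski functional of $A$, set $\phi(x) = \chi(\| x \|_A) x$. Then $\phi$ is a diffeomorphism from the interior of $\lambda A$ onto $\RR^n$. It is the identity on $A$, and
$\| D \phi \| / (1 + |\phi|)^2$ is bounded. Restrict $Z$ to the interior of $\lambda A$ and push it forward by $\phi$. This yields a cycle $\tilde{Z}$ in $\RR^n$ that coincides with $Z$ in the interior of $A$.

\medskip
The convex function $V$ is Lipschitz on $A$. For large $j$, the function
$$ x \mapsto \min_{y \in A} \left[ V(y) + j |x - y| \right] $$
is convex and $j$-Lipschitz, it equals $V$ on $A$, and it is at least $\min_A V + j \cdot {\rm dist}(x, A)$. Let $V_j$ be its convolution with a smooth probability density supported in the ball of radius $1 / j^2$ about the origin.
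The probability measure $\mu^j$ whose density is proportional to $e^{-V_j}$ is regular. The functions $e^{-V_j}$ converge to $e^{-V}$ uniformly on $A$, they converge to zero outside $A$, and they are dominated by a fixed multiple of $e^{-|x|}$.
Recall that $\| Z \|(\lambda A) < \infty$. By (B) and dominated convergence,
$$ Cov(\mu^j) \longrightarrow Cov(\mu_A), \qquad \int e^{-V_j} d \| \tilde{Z} \| \longrightarrow \int_A e^{-V} d \| Z \| \leq M_{\mu}(Z). $$
Apply Theorem \ref{thm_regular} and (\ref{eq_KLS2}) to $\mu^j$ and $\tilde{Z}$, and restrict the filling to the interior of $A$. Given $\eps > 0$, for a sufficiently large $j$ we obtain a chain $F_A$ in the interior of $A$, whose boundary there is $Z$, such that
\begin{equation}
\int e^{-V} d \| F_A \| \leq \Lambda' \sqrt{C_0 \| Cov(\mu_A) \|} \cdot M_{\mu}(Z) + \eps. \label{eq_local}
\end{equation}
Now let $A$ run through an increasing sequence of such bodies whose interiors cover $\Omega$, and let $\eps \rightarrow 0$. Then $Cov(\mu_A) \rightarrow Cov(\mu) \leq \Id$.
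By (\ref{eq_local}), (A) and a diagonal argument, a subsequence of the chains $F_A$ converges to a chain $F$ in $\Omega$ with $\partial F = Z$ and $M_{\mu}(F) \leq \Lambda' \sqrt{C_0} \cdot M_{\mu}(Z)$.
\end{proof}

For part (iii) we use the fact that a real hypersurface with an integer boundary is an average of integer hypersurfaces with the same boundary.
This is due to Hardt and Pitts \cite{HP}, and we include the short argument.

\begin{proof}[Proof of Theorem \ref{thm_measure}, part (iii)]
By part (ii), the integer cycle $Z$ bounds a real chain $T$ with $M_{\mu}(T) \leq C M_{\mu}(Z)$. By part (i), it also bounds some integer chain $F_0$.
Identify $(n-1)$-dimensional chains with vector-valued measures. Then $F_0 = \theta \nu \cdot \cH^{n-1}|_S$, where $S$ is a countably rectifiable set with unit normal $\nu$ and $\theta$ is integer-valued.
Since $T - F_0$ is a cycle and $\Omega$ is convex, $T = F_0 + Du$ for a function $u$ of locally bounded variation. For $a \in [0,1]$ set
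$$ F_a' = F_0 + D \lfloor u + a \rfloor. $$
By the coarea formula \cite[Theorem 3.40]{AFP}, for almost all $a$ the integer-valued function $\lfloor u + a \rfloor$ has locally bounded variation. For these $a$, the chain $F_a'$ is an integer chain with boundary $Z$.
We claim that
\begin{equation}
\int_0^1 \| F_a' \| \, da \leq \| T \| \label{eq_round}
\end{equation}
as measures. Outside $S$ we have $\| F_a' \| \leq \sum_{i \in \ZZ} |D 1_{\{ u \geq i - a \}}|$ and $\| T \| = |Du|$, so there (\ref{eq_round}) follows from the coarea formula.
On $S$, let $u^+$ and $u^-$ be the two traces of $u$, see \cite[Theorem 3.77]{AFP}. With respect to $\cH^{n-1}|_S$, the density of $\| T \|$ is $|\theta + u^+ - u^-|$, and for almost all $a$ the density of $\| F_a' \|$ is
$$ \left| \theta + \lfloor u^+ + a \rfloor - \lfloor u^- + a \rfloor \right|. $$
As $a$ varies in $[0,1]$, the expression inside the absolute value takes at most two consecutive integer values, and its average is $\theta + u^+ - u^-$.
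The absolute value is affine between consecutive integers, hence (\ref{eq_round}) holds on $S$ as well. Consequently, $M_{\mu}(F_a') \leq M_{\mu}(T)$ for some $a$.
\end{proof}

Theorems \ref{thm_main}, \ref{thm_forms} and \ref{thm_two} are parts (i), (ii) and (iii) of Theorem \ref{thm_measure} for the uniform probability measure on $K$. It remains to prove the lower bound.

\begin{proof}[Proof of Proposition \ref{prop_lower}]
Let $r = \sqrt{k+2}$ and $Q = (-\sqrt{3}, \sqrt{3})^{n-k}$. The closure of $\{ x \in \RR^k \, ; \, |x| < r \} \times Q$ is an isotropic convex body, and $Z = \{ 0 \} \times Q$ is a cycle in it. Suppose that $\partial F = Z$.

\medskip
For real or integer coefficients, test $F$ against $d (\psi(x) \vphi(z) dz) = \vphi \, d \psi \wedge dz$. Here $dz$ is the volume form of $Q$, the function $\psi$ is smooth and $1$-Lipschitz with compact support in the open ball,
and $\vphi: Q \rightarrow [0,1]$ is smooth with compact support. This form has norm at most one, so the mass of $F$ is at least $\psi(0) \int_Q \vphi$. The latter number can be made arbitrarily close to $r \cdot Vol_{n-k}(Q)$.

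\medskip
For coefficients in $\ZZ_2$, slice $F$ by the projection to $Q$. Almost every slice is a one-dimensional chain in the open ball whose boundary is the center. Such a chain meets almost every concentric sphere of radius less than $r$, so its length is at least $r$.
Integrating over $Q$ gives the same lower bound.
\end{proof}

\end{document}
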